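\documentclass[11pt]{article}

\usepackage{amsthm, amsmath, amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\title{On the number of moduli \\ of a variety of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that, in each dimension, the number of moduli of a variety of
general type is at most a constant times its canonical volume. The same
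holds for stable pairs with coefficients in a DCC set, and the linear
order of growth is optimal. For canonically embedded manifolds we give an
explicit constant, which is asymptotically within a factor $2$ of the
best one.
\end{abstract}

\section{Introduction}

Let $X$ be a complex projective manifold of dimension $n\geq 1$, with
plurigenera $P_l(X)=h^0(X,lK_X)$. Its canonical volume is:
$$\vol(X)=\lim_{l\to\infty}\frac{n!\,P_l(X)}{l^n},$$
and $X$ is of general type when this number is positive. Call an algebraic
family of varieties {\em effective} if every isomorphism class occurs in
it at most countably often, and {\em birationally effective} if the same
is true of every birational class. Define:
$$M_n(v)=\max \dim U,$$
where $U$ runs over the bases of the birationally effective families of
projective manifolds of dimension $n$ and volume $v>0$. This is the
dimension of the moduli space of their canonical models. The problem we
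study is the growth of $M_n(v)$ with $v$.

For curves Riemann's number $3g-3=P_2$ gives $M_1(v)=\frac32 v$. For
surfaces the question goes back to Enriques and Castelnuovo. Catanese
\cite{Catanese} proved that a minimal surface of general type has at most
$10\chi+3K^2+\mathrm{const}$ moduli, and by Noether's inequality this is
linear in the volume.

In higher dimensions a fixed pluricanonical map is birational
\cite{HM,Takayama,Tsuji}. Hence $X$ is birational to a hypersurface of
degree $O(v)$ in $\bP^{n+1}$, and a count of coefficients gives
$M_n(v)=O(v^{n+1})$. Linear bounds in the volume are known for the order
of the birational automorphism group, by Hacon, McKernan and Xu
\cite{HMX1}, and for the Chern numbers when $K_X$ is ample and $X$ is
smooth \cite{DuSun}. The difficulty in the general case is that
canonical models are singular, with no uniform bound for their Cartier
index, and to our knowledge no linear bound for $M_n(v)$ was available
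for $n\geq 3$. We prove the following (see \ref{general}):
\medskip

\noindent{\bf Theorem.}
{\em For every $n$ there is an integer $r$ such that the number of moduli
of an $n$-dimensional variety of general type is at most its plurigenus
$P_r$. Moreover $M_n(v)\leq 2r^n\, v$.}
\medskip

The moduli spaces of varieties of general type are compactified by stable
varieties, and more generally one has the moduli spaces of stable pairs
$(X,\Delta)$, see \cite{KollarFamilies}. Here $X$ may be reducible and its
components may be rational. These spaces are of finite type when the
dimension and the volume $(K_X+\Delta)^n$ are fixed and the coefficients
of $\Delta$ lie in a set satisfying the descending chain condition (DCC)
\cite{Alexeev,HMX3}. Our main result bounds their dimension (see
\ref{main}):
\medskip

\noindent{\bf Theorem.}
{\em Fix $n$ and a DCC set $I\subset[0,1]\cap\bQ$. There is a constant
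$c=c(n,I)$ such that every effective family of stable pairs of dimension
$n$ and volume $v$, with coefficients in $I$, has dimension at most
$c\,v$.}
\medskip

The order of growth cannot be improved, and the hypothesis on the
coefficients cannot be dropped (\ref{optimal}). The constants are explicit
in terms of the degree of a birational pluricanonical map. In particular
they are entirely explicit for smooth minimal models (\ref{nef}). For
canonically embedded manifolds we come close to the best constant (see
\ref{embedded}):
\medskip

\noindent{\bf Proposition.}
{\em An effective family of $n$-dimensional projective manifolds with very
ample canonical bundle and volume $v$ has dimension at most
$$\frac{2}{n+2}\binom{2n+4}{n+1}\,v .$$}

There is also a linear bound for polarized minimal varieties of any
Kodaira dimension (\ref{polarized}).

The proof has two parts. The first is a count of moduli. We project $X$
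birationally to a hypersurface, and we observe that the first order
variations of its equation are adjoint forms (\ref{adjoint}). For plane
curves of fixed geometric genus this is classical, see
\cite{AC,DiazHarris,Zariski}. We use it in every dimension, both for $X$
and for those components of the boundary which survive the projection. The
ramification divisor of a further projection to $\bP^n$ allows us to
compare the resulting number with the volume.

The second part is a rigidity statement (\ref{rigidity}): whatever is lost
in the projection carries no moduli. For canonical models with empty
boundary this is clear, since they are determined by their function
fields. For pairs, the contracted components and the non-canonical
singularities have to be recovered. We show that they are governed by
monomial valuations on a resolution of the hypersurface. The reduction to
such valuations is borrowed from the proofs of the DCC for volumes in
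\cite{Alexeev,HMX1}.

\vskip 5pt

Our estimates concern the dimension of the moduli space. We do not know
whether its Zariski tangent spaces also have dimension linear in the
volume.

\section{Hypersurfaces of projective space}

In this section we express the number of moduli as a transcendence degree,
and we bound it by means of a hypersurface model.

\subsection{Number of moduli}

A pair $(X,\Delta)$ consists of a reduced complex projective scheme $X$ of
pure dimension and an effective $\bQ$-divisor $\Delta$ on it. We write
$(X,\Delta)^\sigma$ for its conjugate under $\sigma\in\Aut(\bC)$.
Transcendence degrees are taken over $\bQ$.

\begin{definition}
We denote by $t(X,\Delta)$ the least transcendence degree of a subfield
$k\subset\bC$ such that $(X,\Delta)^\sigma\cong(X,\Delta)$ for all
$\sigma\in\Aut(\bC/k)$. For an irreducible $X$ we denote by $t_b(X)$ the
least transcendence degree of a subfield $k$ such that $X^\sigma$ is
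birational to $X$ for all $\sigma\in\Aut(\bC/k)$.
\end{definition}

\begin{lemma}\label{families}
An effective family of pairs over a variety $U$ has a member with
$t(X,\Delta)\geq\dim U$. A birationally effective family of varieties over
$U$ has a member with $t_b(X)\geq\dim U$.
\end{lemma}

\begin{proof}
We may assume that $U$ is irreducible. The family is defined over a
countable algebraically closed field $k_0\subset\bC$. Take $u\in U(\bC)$
generic over $k_0$, and a field $k$ which computes $t(X_u,\Delta_u)$. For
$\sigma\in\Aut(\bC/k_0k)$ we have:
$$(X_{\sigma(u)},\Delta_{\sigma(u)})\cong(X_u,\Delta_u)^\sigma
\cong(X_u,\Delta_u).$$
Thus the orbit of $u$ is countable. The field $k_0k$ is countable, so a
complex number transcendental over it has an uncountable orbit. Hence $u$
is algebraic over $k_0k$, and $\dim U\leq\trdeg k$. The proof of the
birational statement is the same.
\end{proof}

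\subsection{Adjoint forms}

The basic count is the following:

\begin{lemma}\label{adjoint}
Let $V$ be a connected projective manifold of dimension $e\geq0$, and let
$f:V\to\bP^{e+1}$ be a morphism which is generically finite onto a
hypersurface $W$. Set $H=f^*\cO(1)$. Then $W\subset\bP^{e+1}$ is defined
over a field of transcendence degree at most
$$h^0(V,K_V+(e+2)H).$$
\end{lemma}

\begin{proof}
For $e=0$ this says that a point of $\bP^1$ has one coordinate. Assume
$e>0$. Let $F$ be the irreducible equation of $W$, of degree $d$,
normalized so that one coefficient is $1$. Let $\tau$ be the transcendence
degree of the field generated by its coefficients.

For a derivation $\delta:\bC\to\bC$, let $F^\delta$ be the form obtained
by applying $\delta$ to the coefficients of $F$. A derivation can be
prescribed freely on a transcendence basis, so the forms $F^\delta$ make
up a complex vector space of dimension $\tau$. By the normalization, no
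nonzero $F^\delta$ is a multiple of $F$.

Since $\cO_W(d)=\omega_W(e+2)$, a form $A$ of degree $d$ pulls back to a
rational section $\rho(A)$ of $K_V+(e+2)H$. It vanishes only if $F$
divides $A$. Therefore it is enough to show that $\rho(F^\delta)$ is
regular at every point $x\in V$.

Take a standard affine chart containing $f(x)$, with coordinates
$y_1,\dots,y_{e+1}$, and write $F_i=\partial F/\partial y_i$. In this chart
$\rho(A)=A(y)\,\eta$, where $\eta$ is the Poincar\'e residue. It satisfies:
$$F_i(y)\,\eta=\pm\, dy_1\wedge\dots\wedge\widehat{dy_i}\wedge\dots\wedge
dy_{e+1},$$
so each $F_i(y)\eta$ is regular at $x$. The derivation $\delta$ extends to
a derivation $\tilde\delta$ of $\cO_{V,x}$: let it act on the coefficients
of the polynomials in a system of \'etale coordinates at $x$, and then
lift it along the \'etale map. Applying $\tilde\delta$ to the identity
$F(y)=0$ we find:
$$F^\delta(y)=-\sum_i F_i(y)\,\tilde\delta(y_i).$$
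Hence $F^\delta(y)\eta$ is regular at $x$.
\end{proof}

\subsection{Projections}\label{projections}

Let $Y$ be a connected projective manifold of dimension $n$, and let $H$ be
a divisor such that $|H|$ is base point free and defines a birational
morphism onto its image. Choose $n+2$ general sections of $H$. They define
a birational morphism $f$ onto a hypersurface $W\subset\bP^{n+1}$ (a
hyperplane if $h^0(H)=n+1$). The first $n+1$ sections have no common zero,
so we obtain:
\begin{equation}\label{diagram}
\pi:\ Y\overset{f}{\longrightarrow}W\longrightarrow\bP^n,
\end{equation}
where the second map is finite. By the Hurwitz formula the ramification
divisor $R\geq0$ of $\pi$ satisfies:
\begin{equation}\label{hurwitz}
R\sim K_Y+(n+1)H.
\end{equation}
From \ref{adjoint} we get:

\begin{corollary}\label{birational}
We have $t_b(Y)\leq h^0(K_Y+(n+2)H)$.
\end{corollary}

To compare this number with a volume we use:

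\begin{lemma}\label{degree}
Let $G$ be an effective divisor on $Y$ and set $A=K_Y+G+(n+2)H$. Then
$h^0(A)\leq\vol(A)+n$.
\end{lemma}

\begin{proof}
By (\ref{hurwitz}) we have $A\sim H+R+G$, so the image of the rational map
given by $|A|$ has dimension $n$. It is nondegenerate in a projective
space of dimension $h^0(A)-1$, hence its degree is at least $h^0(A)-n$. On
the other hand the degree is at most the top self-intersection of the
moving part of $|A|$ on a resolution, which is at most $\vol(A)$.
\end{proof}

\section{Stable pairs}

We extend \ref{birational} from birational classes to isomorphism classes
of pairs. A pair $(X,\Delta)$ is {\em stable} if it is semi log canonical
and $K_X+\Delta$ is ample \cite{KollarSing,KollarFamilies}. In the first
two subsections $X$ is normal and irreducible of dimension $n$, so that the
pair is log canonical. In the last one we treat the gluing of components.

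\subsection{Rigidity}\label{setting}

Let $p:Y\to X$ be a log resolution of $(X,\Delta)$, and let $\Delta_Y$ be
the sum of the strict transform of $\Delta$ and of the reduced exceptional
divisor. Then $K_Y+\Delta_Y-p^*(K_X+\Delta)$ is effective and exceptional,
so:
\begin{equation}\label{samevolume}
\vol(K_Y+\Delta_Y)=(K_X+\Delta)^n.
\end{equation}
Let $H$, $W$ and $\pi$ be as in \S\ref{projections}. Let $G_1,\dots,G_s$
be those components of $\Delta_Y$ for which
$$B_j=\pi(G_j)$$
is a hypersurface of $\bP^n$, and write $G=\sum G_j$.

\begin{proposition}\label{rigidity}
Let $k\subset\bC$ be an algebraically closed subfield over which
$W\subset\bP^{n+1}$ and all the $B_j\subset\bP^n$ are defined. Then $X$
has a model over $k$ on which every component of $\Delta$ is defined over
$k$.
\end{proposition}

\begin{proof}
Choose, over $k$, a projective resolution $Z\to W$ and a reduced simple
normal crossing divisor $\Sigma$ on $Z$, containing the exceptional
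divisors of $Z\to W$ and the inverse image of $\bigcup B_j$. We extend
scalars to $\bC$ and identify the function fields of $X$, $Y$ and $Z$.

Let $E$ be a divisorial valuation of this field. For a rational
$l$-canonical form $\omega\neq 0$ put:
$$\lambda_E(\omega)=1+\frac1l\ord_E(\omega),$$
the order being computed on any smooth model on which $E$ is a divisor.
Write $a(E;X,\Delta)$ and $a(E;Z,\Sigma)$ for the log discrepancies. Fix
$l_0$ such that $l_0(K_X+\Delta)$ is a very ample Cartier divisor, and for
positive multiples $l$ of $l_0$ consider the following spaces of rational
$l$-canonical forms:
$$T_l=H^0(X,l(K_X+\Delta)),\qquad S_l=H^0(Z,l(K_Z+\Sigma)).$$
By the definition of the log discrepancy:
\begin{equation}\label{orders}
\lambda_E\geq a(E;X,\Delta)\geq 0\ \mbox{ on }T_l,\qquad
\lambda_E\geq a(E;Z,\Sigma)\ \mbox{ on }S_l.
\end{equation}
We proceed in three steps.
\medskip

(a) {\em We have $T_l\subset S_l$.} Let $\omega\in T_l$ and let $P$ be a
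prime divisor of $Z$. If $P\subset\Sigma$ then $\ord_P(\omega)\geq-l$ by
(\ref{orders}). If $P\not\subset\Sigma$ then $P$ is not exceptional over
$W$. So it is a prime divisor of the normalization of $W$, hence also of
$Y$, and $\pi(P)$ is a hypersurface. It is none of the $G_j$, by the choice
of $\Sigma$, so it is not a component of $\Delta_Y$. Thus $P$ is a prime
divisor of $X$ not contained in $\Delta$, and $\ord_P(\omega)\geq0$.
\medskip

(b) {\em The subspace $T_l\subset S_l$ is defined over $k$.} For a prime
divisor $E$ of $X$ let $d_E\in[0,1]$ be its coefficient in $\Delta$. By
(a):
\begin{equation}\label{conditions}
T_l=\{\omega\in S_l:\ \lambda_E(\omega)\geq1-d_E
\mbox{ for all prime divisors }E\subset X\}.
\end{equation}
As $K_Z+\Sigma$ is Cartier and log canonical, $a(E;Z,\Sigma)$ is a
nonnegative integer. If it is positive, then by (\ref{orders}) the
condition imposed by $E$ in (\ref{conditions}) is empty. If it is zero,
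then $E$ is a monomial valuation in the local equations of $\Sigma$ at the
generic point of a stratum (see \cite{JM}, \S5). The strata and these
equations are defined over $k$. Therefore $E$ is preserved by the natural
action of $\Aut(\bC/k)$ on the function field of $Z$, and $\lambda_E$ is
invariant under the semilinear action on $S_l$.

It follows that $T_l$ is stable under $\Aut(\bC/k)$. The fixed field of
this group is $k$, so $T_l$ is defined over $k$. This gives a model over
$k$ of $X=\Proj(\bC\oplus\bigoplus_l T_l)$.
\medskip

(c) {\em The components of $\Delta$ are defined over $k$.} Let $E$ be one
of them. By very ampleness there is $\omega\in T_l$ with
$\lambda_E(\omega)=1-d_E<1$. From (a) and (\ref{orders}) we get
$a(E;Z,\Sigma)=0$, so $\lambda_E$ is invariant, as in (b). The homogeneous
ideal of $E$ consists of the forms with $\lambda_E>1-d_E$. Hence it is
defined over $k$.
\end{proof}

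\subsection{Moduli of the boundary}

We now count the parameters of $W$ and of the $B_j$ together.

\begin{proposition}\label{pairs}
In the setting of \S\ref{setting}, the variety $X$ and the components of
$\Delta$ can be defined over an algebraically closed field of
transcendence degree at most
$$h^0(Y,K_Y+G+(n+2)H).$$
\end{proposition}

\begin{proof}
Apply \ref{adjoint} to $Y\to W$ and to each $G_j\to B_j$. Since $|H|$ is
base point free, we have
$h^0(G_j,K_{G_j}+(n+1)H)\leq h^0(G_j,K_{G_j}+(n+2)H)$. So in
\ref{rigidity} we can take $k$ with:
$$\trdeg k\leq h^0(Y,K_Y+(n+2)H)+\sum_j h^0(G_j,K_{G_j}+(n+2)H).$$
The divisor $G$ has simple normal crossings, and
$\bigoplus_j\omega_{G_j}$ is a subsheaf of $\omega_G$. Thus the last sum
is at most $h^0(G,\omega_G((n+2)H))$. Twist the sequence
$$0\longrightarrow\omega_Y\longrightarrow\omega_Y(G)\longrightarrow
\omega_G\longrightarrow0$$
by $(n+2)H$. As $H$ is nef and big, the Kawamata--Viehweg theorem gives
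$H^1(K_Y+(n+2)H)=0$. Hence:
$$h^0(K_Y+(n+2)H)+h^0(\omega_G((n+2)H))=h^0(K_Y+G+(n+2)H).$$
\end{proof}

\subsection{Gluing}\label{gluing}

Let now $(X,\Delta)$ be any stable pair. Let $X_i$ be the components of
the normalization of $X$, and let $\Delta_i$ be the sum of the conductor
and of the inverse image of $\Delta$ on $X_i$. We recall the following
facts (\cite{KollarSing}, \S\S5.1, 5.2). The pairs $(X_i,\Delta_i)$ are log
canonical and stable, and:
\begin{equation}\label{additive}
(K_X+\Delta)^n=\sum_i(K_{X_i}+\Delta_i)^n.
\end{equation}
The normalization $D$ of the conductor, with its different, is a disjoint
union of log canonical stable pairs. It carries an involution $\iota$
preserving the different. The pair $(X,\Delta)$ is determined by the
$(X_i,\Delta_i)$, the conductor and $\iota$.

\begin{lemma}\label{glue}
If all the $X_i$ and all the components of the $\Delta_i$ are defined over
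an algebraically closed field $k\subset\bC$, then
$t(X,\Delta)\leq\trdeg k$.
\end{lemma}

\begin{proof}
The conductor, its normalization $D$ and the different are defined over
$k$. A stable pair has finitely many automorphisms (\cite{KP}, \S5).
Therefore the graph of $\iota$ has a finite orbit under $\Aut(\bC/k)$, and
so it is defined over $k$. Hence $(X,\Delta)^\sigma\cong(X,\Delta)$ for
every $\sigma\in\Aut(\bC/k)$.
\end{proof}

\section{Linear estimates}

We apply the previous results to pluricanonical systems, first for
varieties and then for stable pairs. For $\bQ$-divisors we write
$A\preceq A'$ if $A'-A$ is $\bQ$-linearly equivalent to an effective
$\bQ$-divisor. This implies $\vol(A)\leq\vol(A')$.

\subsection{Pluricanonical maps}

We need the following theorems on effective birationality. The first is in
\cite{HM,Takayama,Tsuji}, the second is \cite{HMX2}, thm.~1.3, and the
third is a case of \cite{Birkar}, thm.~1.1.

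\begin{theorem}\label{effective}
Let $X$ be a normal projective variety of dimension $n$.
\begin{enumerate}
\item There is $m=m(n)$ such that $|mK_X|$ is birational whenever $X$ is
smooth and of general type.
\item For a DCC set $I\subset[0,1]$ there is $m=m(n,I)$ such that
$|\lfloor m(K_X+\Delta)\rfloor|$ is birational whenever $(X,\Delta)$ is log
canonical, with coefficients in $I$, and $K_X+\Delta$ is big.
\item There is $m=m(n)$ such that $|mN|$ is birational whenever $X$ has
canonical singularities, $N$ is a nef and big $\bQ$-Cartier Weil divisor,
and $N-K_X$ is pseudo-effective.
\end{enumerate}
\end{theorem}

In each case we set:
$$r=(n+2)m+1.$$
We take for $H$ the moving part of the given system, on a resolution $Y$
on which it is base point free. If $v$ is the volume of $K_X$, of
$K_X+\Delta$ or of $N$ respectively, then $1\leq H^n\leq m^nv$, and so:
\begin{equation}\label{absorb}
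n\leq r^nv.
\end{equation}

\subsection{Varieties of general type}

\begin{theorem}\label{general}
Let $m$ be as in \ref{effective}, 1). A projective manifold $X$ of general
type and dimension $n$ satisfies:
$$t_b(X)\leq P_r(X)\leq 2r^n\vol(X).$$
In particular $M_n(v)\leq2r^nv$.
\end{theorem}

\begin{proof}
Write $mK_Y\sim H+\Phi$ with $\Phi$ effective. Then:
$$rK_Y\sim K_Y+(n+2)\Phi+(n+2)H.$$
The first inequality follows from \ref{birational}, and the second from
\ref{degree} and (\ref{absorb}). For the last statement apply
\ref{families}.
\end{proof}

\begin{remark}\label{nef}\em
The proof uses only that $|mK_X|$ is birational for the given $X$. If $X$
is smooth and $K_X$ is nef and big, one may take $m=\binom{n+2}{2}+1$, by
Koll\'ar's version of the Angehrn--Siu theorem (\cite{KollarPairs},
thm.~5.9).
\end{remark}

When the canonical bundle is very ample, Castelnuovo's method gives a much
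better constant.

\begin{proposition}\label{embedded}
An effective family of $n$-dimensional projective manifolds with very
ample canonical bundle and $K^n=v$ has dimension at most
$\frac{2v}{n+2}\binom{2n+4}{n+1}$.
\end{proposition}

\begin{proof}
Birational members are isomorphic, being canonical models. By
\ref{families} and \ref{birational}, with $H=K_X$, it is enough to bound
$h^0(X,(n+3)H)$.

Let $C$ be a general curve section of $X$ and $\Gamma$ a general hyperplane
section of $C$. Then $\Gamma$ consists of $v$ points and $K_C=nH$. The
genus of a curve of degree $v$ is at most $\binom{v-1}{2}$, so $v\geq n+3$.
Let $\gamma_j$ be the rank of the restriction
$H^0(C,jH)\to H^0(\Gamma,jH)$. The sequence $\gamma_j$ is nondecreasing,
$\gamma_0=1$, and $\gamma_{n+1}=v-1$ by Riemann--Roch.

The monodromy group of $\Gamma$ is the full symmetric group (\cite{ACGH},
ch.~III \S1). Hence any $\gamma_j$ points of $\Gamma$ impose independent
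conditions on $H^0(C,jH)$. Multiplying sections we obtain:
$$\gamma_{i+j}\geq\min(v,\gamma_i+\gamma_j-1).$$
For $1\leq j\leq n+1$ put $q=\lfloor(n+1)/j\rfloor$. Since
$\gamma_{qj}\leq v-1$, we get $q(\gamma_j-1)\leq v-2$. Moreover
$2qj\geq(q+1)j\geq n+2$. Therefore:
$$\gamma_j\leq1+\frac{2jv}{n+2}\leq\frac{2v}{n+2}\,(j+1).$$
The bound $\gamma_j\leq\frac{2v}{n+2}(j+1)$ is trivially true for $j=0$ and
for $j\geq n+2$.

The restriction sequences of the successive hyperplane sections of $X$ now
give, coefficient by coefficient:
$$\sum_{l\geq0}h^0(X,lH)z^l\ \leq\ \frac{\sum_j\gamma_jz^j}{(1-z)^n}
\ \leq\ \frac{2v}{n+2}\cdot\frac1{(1-z)^{n+2}}.$$
We conclude by comparing the coefficients of $z^{n+3}$.
\end{proof}

\begin{remark}\em
Smooth hypersurfaces of degree $n+3$ in $\bP^{n+1}$ have $K=\cO(1)$ and
$v=n+3$, and they depend on $\binom{2n+4}{n+1}-(n+2)^2$ moduli. So the
constant in \ref{embedded} exceeds the best one by a factor at most
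$2+o(1)$ as $n\to\infty$.
\end{remark}

\subsection{Polarized varieties}

The same count applies in any Kodaira dimension, once a polarization is
chosen.

\begin{proposition}\label{polarized}
Let $m$ be as in \ref{effective}, 3). Let $X$ be a projective variety of
dimension $n$ with canonical singularities and $K_X$ nef, and let $L$ be a
nef and big $\bQ$-Cartier Weil divisor on $X$. Then:
$$t_b(X)\leq2r^n(K_X+L)^n.$$
\end{proposition}

\begin{proof}
Take $N=K_X+L$, and let $p:Y\to X$ be the resolution carrying $H$. We have
$H\preceq m\,p^*N$, and $K_Y-p^*K_X$ is effective and exceptional. As $L$
is big:
$$\vol(K_Y+(n+2)H)\leq\vol(K_X+(n+2)mN)\leq r^nN^n.$$
Now use \ref{birational}, \ref{degree} and (\ref{absorb}).
\end{proof}

\subsection{Main result}

Fix a DCC set $I\subset[0,1]\cap\bQ$. Let $a$ be the least positive element
of $I\cup\{1\}$, let $m=m(n,I\cup\{1\})$ be as in \ref{effective}, 2), and
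let $r=(n+2)m+1$.

\begin{theorem}\label{main}
A stable pair $(X,\Delta)$ of dimension $n$ with coefficients in $I$
satisfies:
$$t(X,\Delta)\leq2\left(\frac ra\right)^n(K_X+\Delta)^n.$$
Hence an effective family of such pairs of volume $v$ has dimension at most
$2(r/a)^nv$.
\end{theorem}

\begin{proof}
Assume first that $X$ is normal and irreducible, and allow coefficients in
$I\cup\{1\}$. Put $v=(K_X+\Delta)^n$. Take a log resolution $p:Y\to X$ on
which the moving part $H$ of $|\lfloor m(K_X+\Delta)\rfloor|$ is base point
free, and use the notation of \S\ref{setting}. We have:
$$H\preceq m(K_Y+\Delta_Y),\qquad G\leq\frac1a\Delta_Y,\qquad
-K_Y\preceq(n+1)H,$$
the last by (\ref{hurwitz}). Since $a\leq1$ it follows that:
\begin{align*}
K_Y+G+(n+2)H
&\preceq\frac1a(K_Y+\Delta_Y)-\Big(\frac1a-1\Big)K_Y+(n+2)H\\
&\preceq\frac1a(K_Y+\Delta_Y)+\Big(\frac{n+1}a+1\Big)H\\
&\preceq\frac ra\,(K_Y+\Delta_Y).
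\end{align*}
By \ref{degree}, (\ref{samevolume}) and (\ref{absorb}):
$$h^0(K_Y+G+(n+2)H)\leq(r/a)^nv+n\leq2(r/a)^nv.$$
By \ref{pairs}, the variety $X$ and the components of $\Delta$ are defined
over an algebraically closed field of transcendence degree at most
$2(r/a)^nv$.

In general we apply this to each of the pairs $(X_i,\Delta_i)$ of
\S\ref{gluing}, whose coefficients lie in $I\cup\{1\}$. Let $k$ be the
algebraic closure of the compositum of the fields so obtained. By
(\ref{additive}) we have $\trdeg k\leq2(r/a)^n(K_X+\Delta)^n$. The first
statement now follows from \ref{glue}, and the second from
\ref{families}.
\end{proof}

\begin{remark}\label{optimal}\em
Fix a manifold $V$ of general type and dimension $n-1\geq 1$, and let $C$
vary in an effective family of curves of genus $g\geq 2$ of dimension
$3g-3$. The products $C\times V$ form a birationally effective family,
because a projective manifold has only countably many fibrations over
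curves of positive genus. Their volume is $v=n(2g-2)\vol(V)$. So for these
values of $v$:
$$M_n(v)\geq\frac{3}{2n\vol(V)}\,v.$$
Thus the linear order is optimal. Taking for $V$ the examples of small
volume in \cite{ETW}, we also see that the best constant grows at least
doubly exponentially with $n$.

Some restriction on the coefficients is necessary: the line with $s\geq3$
distinct points of coefficient $3/s$ has volume $1$ and $s-3$ moduli.
\end{remark}

\end{document}
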